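\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\bM{\mathbb{M}}
\def\bF{\mathbb{F}}
\def\E{\mathbb{E}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\cM{\mathcal{M}}
\def\Tr{\mathrm{Tr}\,}
\def\diag{\mathrm{Diag}}
\def\eps{\varepsilon}

\begin{document}

\centerline{\LARGE\bf Coarse and uniform embeddings}
\bigskip
\centerline{\LARGE\bf into Schatten classes}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For $1\le p,q\le2$ both $\ell_p$ and $L_p$ embed coarsely and uniformly into $\ell_q$. We show
that the noncommutative versions of these facts are false. Let $1<q<2$. The Schatten class $S_p$
embeds coarsely or uniformly into $S_q$ if and only if $p=q$ or $p=2$. For $1\le p<2$, the
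$L_p$-space of a von Neumann algebra which is not of type I has no such embedding into $S_q$,
even when $p=q$. In the main cases the domain is finitely representable in $S_q$, so no
invariant of finite subsets can give the result. The proof estimates the derivative of a
Gaussian average of the embedding, taken at many widely separated scales.

\bigskip\noindent
{\it AMS classification:} 46B80; 46B85; 46L52; 47B10

\medskip\noindent
{\it Keywords:} Schatten class; noncommutative $L_p$-space; coarse embedding; uniform
embedding; $K$-convexity; Pauli matrices; concentration of measure
\end{abstract}

\section*{Introduction}

For a map $f$ between Banach spaces put
$$
\omega_f(t):=\sup_{\|x-y\|\le t}\|f(x)-f(y)\|,\qquad
\rho_f(t):=\inf_{\|x-y\|\ge t}\|f(x)-f(y)\|.
$$
It is a {\it coarse embedding} if $\omega_f$ is finite and $\rho_f(t)\to\infty$ as
$t\to\infty$. It is a {\it uniform embedding} if $\omega_f(t)\to0$ as $t\to0$ and
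$\rho_f(t)>0$ for all $t>0$. No rate is prescribed, and for this reason such maps can lose much
of the linear structure.

The classical spaces show how much can be lost. For $1\le p\le2$ the space $L_p$ embeds in both
senses into Hilbert space, and Hilbert space embeds in both senses into every $\ell_q$ (see
\cite{AMM,No}). Hence
\begin{equation}\label{F-0.1}
\mbox{$\ell_p$ and $L_p$ embed coarsely and uniformly into $\ell_q$},\qquad1\le p,q\le2.
\end{equation}
The restriction $p\le2$ is necessary. Mendel and Naor \cite{MN} proved that if $E$ embeds
coarsely or uniformly into a space $F$ of nontrivial type, then the infimum of the cotypes of
$E$ is at most that of $F$.

The noncommutative counterpart of $\ell_p$ is the {\it Schatten class} $S_p$ of compact
operators on $\ell_2$ with $\|x\|_p:=(\Tr|x|^p)^{1/p}<\infty$. The counterpart of $L_p$ is the
space $L_p(\cR)$ of the hyperfinite II$_1$ factor $\cR$. It is natural to ask whether
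\eqref{F-0.1} remains true for them, and in particular:
\begin{itemize}
\item[(A)] Does $S_p$ embed coarsely or uniformly into $S_q$ when $q<p<2$?
\item[(B)] Does $L_q(\cR)$ embed coarsely or uniformly into $S_q$ when $q<2$?
\end{itemize}
Linear embeddings were ruled out in both cases by Arazy and Lindenstrauss \cite{AL}; see
\cite{CPS} for a recent account of the isometric theory. In view of \eqref{F-0.1}, this says
nothing about (A) and (B). We know of no earlier answer to either question.

The usual obstructions are not available here. The space $L_q(\cR)$ is finitely representable
in $S_q$, and so is $S_p$ for $q<p<2$ by the work of Junge \cite{Ju} (see also \cite{PX}). By a
theorem of Ostrovskii \cite{Os}, all their locally finite subsets therefore admit bi-Lipschitz
embeddings into $S_q$. Their unit balls are uniformly homeomorphic to that of $S_q$ through the
Mazur maps \cite{Ri}. Kalton and Randrianarivony \cite{KR} treated targets such as
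$\ell_q\oplus\ell_2$ by asymptotic methods, but for embeddings with linear growth of $\rho_f$.
Asymptotic obstructions to general coarse embeddings were found by Kalton \cite{Ka} and by
Baudier, Lancien and Schlumprecht \cite{BLS}. They concern non-reflexive domains and targets
like Tsirelson's space, respectively.

In this paper we answer (A) and (B) in the negative for every $1<q<2$. Section 1 collects the
facts on Gaussian averages that we need. In Section 2 we show that averaging over a Gaussian
matrix of large size hardly changes a map, even if the matrix has a large norm (Proposition
\ref{P-2.1}). This uses the noncommutativity, and in Section 3 it gives a lower bound for the
derivative of an averaged embedding (Proposition \ref{P-3.2}). Section 4 shows that finitely many
rows and columns of the target cannot carry this derivative (Proposition \ref{P-4.1}). In
Section 5 we obtain many almost disjoint derivatives, whose sum is too large. This proves the
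main result (Theorem \ref{T-5.1}) and leads to the list of all Schatten classes which embed into
$S_q$ (Theorem \ref{T-5.3}).

Our reference for noncommutative $L_p$-spaces is \cite{PX}.

\section{Gaussian averages of maps}

Throughout the paper $1<q<2$ and $q':=q/(q-1)$. Unless stated otherwise, $1\le p<2$. Domains of
maps are regarded as real spaces. For a seminormed space $E$ let $\cL(E)$ be the set of Borel
maps $h:E\to S_q$ such that
$$
\|h(x)-h(y)\|_q\le1+\|x-y\|,\qquad x,y\in E.
$$
For an integrable random vector $Z$ write $h_Z(x):=\E h(x+Z)$. If $h\in\cL(E)$, then
$h_Z\in\cL(E)$. We also write $\|Z\|_{(2)}:=(\E\|Z\|^2)^{1/2}$, with the norm of the space in
which $Z$ takes its values.

\begin{lemma}\label{L-1.1}
If a separable Banach space $E$ embeds coarsely or uniformly into $S_q$, then there are
$f\in\cL(E)$ and $t_0>0$ such that
\begin{equation}\label{F-1.1}
\|f(x)-f(y)\|_q\ge100\quad\mbox{whenever}\quad\|x-y\|\ge t_0.
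\end{equation}
\end{lemma}

\begin{proof}
For either kind of embedding $f_0$ there are $\delta,a,t>0$ with $\omega_{f_0}(\delta)\le a$ and
$\rho_{f_0}(t)\ge202a$. After rescaling both spaces we have $\delta=a=1$. Subdividing segments
gives $\omega_{f_0}(r)\le1+r$. Take a countably valued Borel map $z:E\to E$ with
$\|z(x)-x\|\le1/2$, and put $f:=\frac12f_0\circ z$.
\end{proof}

Interpolation between $S_1$ and $S_2$ gives two standard inequalities. The first is type $q$:
for independent random signs $\eps_i$,
\begin{equation}\label{F-1.2}
\E\Big\|\sum_i\eps_iy_i\Big\|_q^q\le\sum_i\|y_i\|_q^q.
\end{equation}
The second is the Hausdorff-Young inequality
$(\sum_u\|\hat\varphi(u)\|_q^{q'})^{1/q'}\le\max_v\|\varphi(v)\|_q$ for
$\varphi:\bF_2^j\to S_q$, where $\hat\varphi(u):=2^{-j}\sum_v(-1)^{u\cdot v}\varphi(v)$. By
H\"older's inequality it implies
\begin{equation}\label{F-1.3}
2^{-j}\sum_u\|\hat\varphi(u)\|_q\le2^{-j/q'}\max_v\|\varphi(v)\|_q.
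\end{equation}

By \eqref{F-1.2} and Pisier's theorem \cite{Pi1}, $S_q$ is {\it $K$-convex}. In the Gaussian
form (see \cite{Pi2}) this means that there is a constant $K=K(q)$ such that
\begin{equation}\label{F-1.4}
\Big\|\sum_i\gamma_i\,\E[\gamma_i\varphi(\gamma)]\Big\|_{(2)}\le K\|\varphi(\gamma)\|_{(2)}
\end{equation}
for every finite standard Gaussian sequence $\gamma=(\gamma_i)$ and every square integrable
$S_q$-valued $\varphi$. The letter $K$ will always denote this constant.

All Gaussian vectors below are centered. We write $Z_0\prec Z$ if the covariance of $Z_0$ is at
most that of $Z$. Then $Z$ is distributed as $Z_0+Z_1$ with an independent Gaussian $Z_1$, so
Jensen's inequality gives
\begin{equation}\label{F-1.5}
\|T(Z_0)\|_{(2)}\le\|T(Z)\|_{(2)}\quad\mbox{for every linear map $T$}.
\end{equation}
The next lemma is a known consequence of $K$-convexity; compare \cite{HN}. Here $D$ denotes the
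Fr\'echet derivative.

\begin{lemma}\label{L-1.2}
Let $E$ be finite-dimensional, $Z$ a non-degenerate Gaussian vector in $E$ and $Z_0\prec Z$. If
$h:E\to S_q$ is a Borel map of at most linear growth, then $h_Z$ is smooth, and for every
$x\in E$:
\begin{itemize}
\item[\rm(1)] $\|Dh_Z(x)Z_0\|_{(2)}\le K\|h(x+Z)\|_{(2)}$.
\item[\rm(2)] $\|Dh_Z(x)Z_0\|_{(2)}\le K(1+\|Z_0\|_{(2)})$ if $h\in\cL(E)$.
\end{itemize}
\end{lemma}

\begin{proof}
Smoothness follows by differentiating the Gaussian density. Write $Z=Z_0+Z_1$ as above and
$Z_0=\sum_i\gamma_ie_i$. Translating $\gamma_i$ shows that
$Dh_Z(x)e_i=\E[\gamma_ih_{Z_1}(x+Z_0)]$. So (1) follows from \eqref{F-1.4} with
$\varphi(\gamma):=h_{Z_1}(x+Z_0)$ and Jensen's inequality. For (2) use
$\varphi(\gamma):=h_{Z_1}(x+Z_0)-h_{Z_1}(x)$.
\end{proof}

Let $\bM_n$ be the space of real $n\times n$ matrices and $S_p^n:=(\bM_n,\|\cdot\|_p)$. Smaller
matrices are placed in $\bM_n$ by adding zeros. Let $G_n\in\bM_n$ have independent standard
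Gaussian entries, and put $\Gamma_n:=n^{-1/2-1/p}G_n\in S_p^n$. Then
\begin{equation}\label{F-1.6}
\|\Gamma_n\|_{(2)}\le1,\qquad\E\|\Gamma_n\|_\infty\le2n^{-1/p},\qquad
\lim_{n\to\infty}\Pr\bigl(\|\Gamma_n\|_p\ge1/6\bigr)=1.
\end{equation}
The first relation follows from $\|x\|_p\le n^{1/p-1/2}\|x\|_2$, and the second is the usual
bound $\E\|G_n\|_\infty\le2\sqrt n$. The third follows from
$\|x\|_2^2\le\|x\|_p^p\|x\|_\infty^{2-p}$, because $\|G_n\|_2^2\ge n^2/2$ and
$\|G_n\|_\infty\le3\sqrt n$ with probability tending to $1$.

\section{Change of rank}

In this section we compare the average over a Gaussian matrix with an average over matrices of
lower rank and about the same Hilbert-Schmidt norm. Since $p<2$, the latter are much shorter in
$S_p^n$.

\begin{prop}\label{P-2.1}
Let $\sigma,\eps>0$, let $n$ be a sufficiently large power of $2$, and put $Z:=\sigma\Gamma_n$.
There are random matrices $Z',Z''$ with $\E\|Z-Z'\|_p\le\eps$ and $\E\|Z''\|_p\le\eps$ such
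that, for all sufficiently large $R$ and $X:=RG_n$,
$$
\E\|h_{Z'}(X)-h_{Z''}(X)\|_q\le\eps\quad\mbox{for all $h\in\cL(S_p^n)$}.
$$
\end{prop}

The proof halves the rank repeatedly. Fix $h\in\cL(S_p^n)$, let $O,O'$ be independent Haar
distributed elements of $O(n)$, and define
$$
m_B(x):=\E\,h(x+OBO')-h(x),\qquad B,x\in\bM_n.
$$
This depends on $B$ only through its singular values, and $\|m_B(x)\|_q\le1+\|B\|_p$. The idea
of comparing averages over neighboring orbits by a vector-valued Fourier estimate is due to
Lafforgue \cite{La}.

\begin{lemma}\label{L-2.2}
Let $j\ge1$, and let $C$ be a real square matrix such that $C\otimes I_{2^j}$ has size at most
$n$. Put
$$
B:=\sqrt2\,C\otimes I_{2^j},\qquad B':=2C\otimes I_{2^{j-1}},\qquad
M:=1+2\|C\otimes I_{2^j}\|_p.
$$
Then for $X=RG_n$,
$$
\E\|m_B(X)-m_{B'}(X)\|_q\le4M\bigl(3\cdot2^{-j/q'}+M/R\bigr).
$$
\end{lemma}

\begin{proof}
For $u,v\in\bF_2^j$ consider the {\it Pauli matrices} defined by $\Phi_ue_w:=e_{w+u}$ and
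$\Psi_ve_w:=(-1)^{v\cdot w}e_w$, $w\in\bF_2^j$. They are real symmetric involutions with
$\Phi_u\Psi_v=(-1)^{u\cdot v}\Psi_v\Phi_u$. If $u\cdot v=1$, then $(\Phi_u+\Psi_v)^2=2I$, so
$C\otimes(\Phi_u+\Psi_v)$ has the singular values of $B$. If $u\cdot v=0$ and $(u,v)\ne(0,0)$,
then $\Phi_u\Psi_v$ is a symmetric involution of trace $0$. Since
$\Phi_u+\Psi_v=\Phi_u(I+\Phi_u\Psi_v)$, in this case $C\otimes(\Phi_u+\Psi_v)$ has the singular
values of $B'$.

Let $u,v$ be independent and uniform, and put
$$
\Theta(x):=\E_{u,v}(-1)^{u\cdot v}m_{C\otimes(\Phi_u+\Psi_v)}(x).
$$
The events $u\cdot v=1$ and $u\cdot v=0$ have probabilities $\alpha:=(1-2^{-j})/2\ge1/4$ and
$\alpha+2^{-j}$. The pair $(0,0)$ has probability $4^{-j}\le2^{-j}$. Hence
\begin{equation}\label{F-2.1}
\|\Theta(x)-\alpha(m_{B'}(x)-m_B(x))\|_q\le2^{-j}M.
\end{equation}

To estimate $\Theta$, fix $O,O'$ and put $a_u:=O(C\otimes\Phi_u)O'$,
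$b_v:=O(C\otimes\Psi_v)O'$ and $\varphi_y(v):=h(y+b_v)-h(y)$. Then $\|\varphi_y(v)\|_q\le M$ and
$$
\E_{u,v}(-1)^{u\cdot v}\bigl(h(x+a_u+b_v)-h(x)\bigr)
=\E_u\hat\varphi_{x+a_u}(u)+2^{-j}\bigl(h(x+a_0)-h(x)\bigr).
$$
The total variation distance between the laws of $X+a_u$ and $X$ is at most
$\|a_u\|_2/R\le M/R$. So \eqref{F-1.3} gives
$$
\E_X\E_u\|\hat\varphi_{X+a_u}(u)\|_q\le\E_X\E_u\|\hat\varphi_X(u)\|_q+M^2/R
\le2^{-j/q'}M+M^2/R.
$$
Averaging over $O,O'$ we obtain $\E\|\Theta(X)\|_q\le M(2^{-j/q'}+2^{-j}+M/R)$. Together with
\eqref{F-2.1} this proves the lemma.
\end{proof}

\noindent
{\it Proof of Proposition \ref{P-2.1}.}\enspace
Let $1\le l<k$ and $n\ge2^k$. Realize $Z$ as $O\Sigma O'$, where $\Sigma$ is the diagonal
matrix of the decreasingly ordered singular values and is independent of $O,O'$. Divide these
values into consecutive groups of size $2^k$, and replace each value by the smallest one in its
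group. This gives a matrix $\Sigma_0\otimes I_{2^k}$. The oscillations of the groups add up to at
most $\|Z\|_\infty$, so $\|\Sigma-\Sigma_0\otimes I_{2^k}\|_p\le2^{k/p}\|Z\|_\infty$. Define
$$
B_j:=2^{(k-j)/2}\,\Sigma_0\otimes I_{2^j},\qquad Z':=OB_kO',\qquad Z'':=OB_lO'.
$$
We have $\|B_j\|_p\le2^{-(k-j)(1/p-1/2)}\|Z\|_p$. By \eqref{F-1.6},
\begin{equation}\label{F-2.2}
\E\|Z''\|_p\le\sigma2^{-(k-l)(1/p-1/2)},\qquad\E\|Z-Z'\|_p\le2\sigma(2^k/n)^{1/p}.
\end{equation}
For $l<j\le k$, Lemma \ref{L-2.2} applies to $(B,B')=(B_j,B_{j-1})$ with $M\le1+2\|Z\|_p$.
Summing over $j$ and averaging over $\Sigma$, we get
\begin{equation}\label{F-2.3}
\E\|h_{Z'}(X)-h_{Z''}(X)\|_q\le12(1+2\sigma)\sum_{j>l}2^{-j/q'}+\frac{4k(1+2\sigma)^2}R.
\end{equation}
Choosing $l$, $k$, $n$ and $R$ large, in this order, makes the right-hand sides in
\eqref{F-2.2} and \eqref{F-2.3} at most $\eps$.\qed

\section{A lower bound for the derivative}

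We first describe the directions in which we differentiate. Let $\Omega\subset\bM_n$ consist of
the matrices with distinct nonzero singular values whose left singular vectors all have nonzero
first coordinate. This is an open cone of full measure. Requiring those coordinates to be
positive determines a singular value decomposition
$$
x=U(x)\Sigma(x)V(x),\qquad U(x),V(x)\in O(n),
$$
in which $U$ and $V$ are smooth on $\Omega$ and invariant under positive dilations. Outside
$\Omega$ we fix any Borel choice of the decomposition.

A {\it block} is a quadruple $(\lambda,s,n,R)$, where $s\ge1$, $R>0$ and $n=2\lambda m$ with
$\lambda$ and $m$ powers of $2$. To a block we attach three independent Gaussian matrices: the
{\it base point} $X:=RG_n$, the {\it averaging matrix} $Z:=3\lambda s\,\Gamma_n$, and $\Gamma_m$.
For $Q\in\bM_{2\lambda}$ and $x\in\bM_n$ put
$$
Q^x:=\lambda^{-1/2-1/p}\,U(x)(Q\otimes\Gamma_m)V(x).
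$$
For fixed $x$ this is a Gaussian matrix. Since $Q\otimes G_m\prec\|Q\|_2G_n$ and
$2^{1/2+1/p}<3$,
\begin{equation}\label{F-3.1}
sQ^x\prec Z\quad\mbox{if $\|Q\|_2\le\lambda$}.
\end{equation}
For such $Q$ and for $h\in\cL(S_p^n)$, Lemma \ref{L-1.2}\,(2) and \eqref{F-1.6} give
\begin{equation}\label{F-3.2}
\|Dh_Z(x)Q^x\|_{(2)}\le K\bigl(s^{-1}+\lambda^{-1/2-1/p}\|Q\|_p\bigr).
\end{equation}

Let $H_0$ be a {\it Hadamard matrix} of order $\lambda$, that is, a matrix of signs with
orthogonal rows. Put
$$
H:=\begin{bmatrix}0&H_0\\0&0\end{bmatrix},\qquad A:=H^X.
$$
We call $A$ the {\it direction} of the block. Note that $\|H\|_2=\lambda$ and
$\|H\|_p=\lambda^{1/2+1/p}$, so that $\|A\|_p=\|\Gamma_m\|_p$.

\begin{lemma}\label{L-3.1}
Given $\lambda$, $s$, a number $t>0$ and an integer $J\ge1$, there are $n$ and $R$ such that the
block $(\lambda,s,n,R)$ has the following properties, for every choice of $H_0$.
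\begin{itemize}
\item[\rm(1)] The conclusion of Proposition \ref{P-2.1} holds for $Z$ and $X$ with $\eps=1/J$.
\item[\rm(2)] $\Pr(\|A\|_p<1/6)\le1/8$, and the total variation distance between the laws of
$X+tA$ and $X$ is at most $1/8$.
\item[\rm(3)] $\E\|h_Z(X+tA)-h_Z(X)\|_q\le t\,\E\|Dh_Z(X)A\|_q+4$ for all $h\in\cL(S_p^n)$.
\end{itemize}
\end{lemma}

\begin{proof}
By Proposition \ref{P-2.1} and \eqref{F-1.6} we can fix $n$ so that the first part of (2) holds
and (1) holds for all large $R$. We show that the other assertions hold for all large $R$. There
are finitely many $H_0$, so it is enough to treat one of them.

Fix $r\in[0,t]$ and the value of $\Gamma_m$. Then $X_r:=X+rA$ equals $R\psi_R(G_n)$, where
$\psi_R(z):=z+(r/R)H^z$. As $R\to\infty$, the maps $\psi_R$ converge to the identity in $C^1$ on
compact subsets of $\Omega$, and they are eventually injective on each such subset. By the change
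of variables formula, the total variation distance $\delta_R(r,\Gamma_m)$ between the conditional
laws of $X_r$ and $X$ tends to $0$. Dominated convergence gives (2). Moreover
$H^{X_r}=H^{\psi_R(G_n)}\to A$ almost surely.

Lemma \ref{L-1.2}\,(2), applied to one-dimensional $Z_0$, bounds the operator norm of $Dh_Z(y)$
by a constant $C$ independent of $h$, $y$ and $R$. In particular
$\|Dh_Z(y)H^y\|_q\le C\|\Gamma_m\|_p$. Therefore
$$
\E\|Dh_Z(X_r)A\|_q\le\E\|Dh_Z(X)A\|_q
+C\,\E\bigl[\|H^{X_r}-A\|_p+\|\Gamma_m\|_p\,\delta_R(r,\Gamma_m)\bigr].
$$
The last term does not depend on $h$, and its integral over $r\in[0,t]$ tends to $0$ by dominated
convergence. Since $h_Z(X+tA)-h_Z(X)=\int_0^tDh_Z(X_r)A\,dr$, we obtain (3).
\end{proof}

Now let $f\in\cL(E)$ satisfy \eqref{F-1.1}. A block is called {\it $J$-admissible} if it has the
properties in Lemma \ref{L-3.1} with $t:=6t_0$. Suppose we are given $J$ blocks
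$(\lambda,s_j,n_j,R_j)$ and linear isometries $\theta_j:S_p^{n_j}\to E$. Let $X_j,Z_j,A_j$ be the
random matrices of the $j$th block, different blocks being independent. Define
\begin{equation}\label{F-3.3}
F(x_1,\dots,x_J):=f\Bigl(\sum_j\theta_jx_j\Bigr),\qquad
g:=F_{\mathbf Z},\qquad T_j:=D_jg(\mathbf X)A_j.
\end{equation}
Here $\mathbf X:=(X_j)_j$, $\mathbf Z:=(Z_j)_j$, and $D_j$ is the derivative in the variable
$x_j$.

\begin{prop}\label{P-3.2}
If all the blocks are $J$-admissible, then $\E\|T_j\|_q\ge1/t_0$ for every $j$ and for every
choice of $\theta_1,\dots,\theta_J$.
\end{prop}

\begin{proof}
Let $\mathbf Z'$ and $\mathbf Z''$ consist of the matrices given by Lemma \ref{L-3.1}\,(1). At
every point,
$$
\|g-F_{\mathbf Z'}\|_q\le1+\sum_i\E\|Z_i-Z_i'\|_p\le2,\qquad
\|F_{\mathbf Z''}-F\|_q\le1+\sum_i\E\|Z_i''\|_p\le2.
$$
If all variables of $F$ except $x_i$ are fixed or averaged, the result belongs to
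$\cL(S_p^{n_i})$. Replacing $Z_i'$ by $Z_i''$ one index at a time therefore gives
$\E\|F_{\mathbf Z'}(\mathbf X)-F_{\mathbf Z''}(\mathbf X)\|_q\le1$. Hence
$\E\|g(\mathbf X)-F(\mathbf X)\|_q\le5$.

Let $\mathbf Y$ be obtained from $\mathbf X$ by replacing $X_j$ with $X_j+tA_j$. By Markov's
inequality and Lemma \ref{L-3.1}\,(2), the three events
$$
\|g(\mathbf X)-F(\mathbf X)\|_q>40,\qquad\|g(\mathbf Y)-F(\mathbf Y)\|_q>40,\qquad
\|tA_j\|_p<t_0
$$
have probabilities at most $1/8$, $1/4$ and $1/8$. Outside them, \eqref{F-1.1} gives
$\|g(\mathbf Y)-g(\mathbf X)\|_q\ge20$. Applying Lemma \ref{L-3.1}\,(3) conditionally on the
$X_i$ with $i\ne j$, we conclude that
$$
10\le\E\|g(\mathbf Y)-g(\mathbf X)\|_q\le6t_0\,\E\|T_j\|_q+4.\qedhere
$$
\end{proof}

\section{Rows and columns of the derivative}

Proposition \ref{P-3.2} leaves us free to choose the isometries. Fix a block $(\lambda,s,n,R)$.
For a power of two $N>n$ define a random isometry $\kappa:S_p^n\to S_p^N$ by
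\begin{equation}\label{F-4.1}
\kappa(y):=(N/n)^{-1/p}\,O(y\otimes I_{N/n})O',
\end{equation}
where $O,O'$ are Haar distributed in $SO(N)$, independent of each other and of the block.

\begin{prop}\label{P-4.1}
Let $P$ be an orthogonal projection of finite rank on $\ell_2$, let $x\in\bM_n$, and let
$h_N\in\cL(S_p^N)$ for each $N$. Put $\xi_N:=D(h_N\circ\kappa)_Z(x)H^x$. Then
$$
\limsup_{N\to\infty}\E\|P\xi_N\|_q\le K\bigl(\lambda^{1/2-1/p}+11\lambda^22^\lambda/s\bigr).
$$
The same bound holds for $\xi_NP$.
\end{prop}

It is essential that the bound does not depend on the rank of $P$.

We introduce some notation. Write $x=U\Sigma V$ as in Section 3. On the space of real-linear
maps $T:\bM_n\to PS_q$ use the norm $|T|:=\|T(Z)\|_{(2)}$. For a unitary $W$ on $\ell_2$, let
$TW$ be the map $b\mapsto T(b)W$. Put
$$
T_\kappa(b):=P\,\bigl[D(h_N\circ\kappa)_Z(x)(UbV)\bigr].
$$
For $\eps\in\{-1,1\}^{2\lambda}$ put $\Delta_\eps:=\diag(\eps)\otimes I_m$ and
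$T_\kappa^\eps(b):=T_\kappa(\Delta_\eps b\Delta_\eps)$. The next lemma follows the method of
Gromov and Milman \cite{GM} for finding almost invariant configurations.

\begin{lemma}\label{L-4.2}
With probability tending to $1$ as $N\to\infty$, there are unitaries $W_\eps$ on $\ell_2$ such
that $|T_\kappa^\eps-T_\kappa W_\eps|\le5K$ for all $\eps\in\{-1,1\}^{2\lambda}$.
\end{lemma}

\begin{proof}
Identify $\kappa$ with $(O,O')$, and give $SO(N)^2$ the metric
$N^{-1/2}(\|O-O_1\|_2+\|O'-O_1'\|_2)$. These groups form a L\'evy family \cite{GM}: if Borel
subsets of them have measure bounded away from $0$, then for every $\delta>0$ the measure of
their $\delta$-neighborhoods tends to $1$.

If $\kappa$ and $\kappa_1$ are at distance at most $\delta$, then
$\|\kappa(y)-\kappa_1(y)\|_p\le n^{1/p}\delta\|y\|_\infty$. Fix $\delta>0$, independent of $N$, so
small that this implies $\|\kappa(x+Z)-\kappa_1(x+Z)\|_{(2)}\le1$. The matrix $UZV$ has the law of
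$Z$. So Lemma \ref{L-1.2}\,(1), applied to $h_N\circ\kappa-h_N\circ\kappa_1$, gives
\begin{equation}\label{F-4.2}
|T_\kappa-T_{\kappa_1}|\le2K
\end{equation}
for such $\kappa,\kappa_1$. By Lemma \ref{L-1.2}\,(2), every $T_\kappa$ belongs to the ball
$|T|\le K(1+3\lambda s)$.

This ball is totally bounded for the pseudometric $d(T,T'):=\inf_W|T-T'W|$, the infimum being
over all unitaries. Indeed, the ranges of the operators $T(b)^*$ span a space of dimension at
most $n^2\,\mathrm{rank}\,P$. If $P'$ is a fixed projection of that rank, then some $TW$ takes
its values in the finite-dimensional space $PS_qP'$.

Cover the ball by finitely many open $d$-balls of radius $K/2$, chosen independently of $N$. For
each $N$ one of them contains $T_\kappa$ with probability bounded away from $0$. Let
$\mathcal U_N$ be the $\delta$-neighborhood of the corresponding set of $\kappa$. Its measure
tends to $1$, and by \eqref{F-4.2} we have $d(T_\kappa,T_{\kappa_1})<5K$ for all
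$\kappa,\kappa_1\in\mathcal U_N$.

Finally put $L:=U\Delta_\eps U^t$, $L':=V^t\Delta_\eps V$ and $\kappa^\eps(y):=\kappa(LyL')$.
Since $N/n$ is even, $L\otimes I_{N/n}$ and $L'\otimes I_{N/n}$ lie in $SO(N)$, so $\kappa^\eps$
has the law of $\kappa$. The map $y\mapsto LyL'$ fixes $x$, preserves the law of $Z$, and sends
$UbV$ to $U\Delta_\eps b\Delta_\eps V$. By the chain rule $T_{\kappa^\eps}=T_\kappa^\eps$. With
probability tending to $1$, all $4^\lambda$ points $\kappa^\eps$, among which is $\kappa$, lie in
$\mathcal U_N$. The lemma follows.
\end{proof}

\noindent
{\it Proof of Proposition \ref{P-4.1}.}\enspace
By \eqref{F-3.2}, the conditional expectation of $\|\xi_N\|_q$ given $\kappa$ is at most $2K$. So
it suffices to prove the bound for a fixed $\kappa$ as in Lemma \ref{L-4.2}. Only $\Gamma_m$ is
then random. For $1\le a\le\lambda<b\le2\lambda$ let $e_{ab}$ be the matrix unit and
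$$
\xi_{ab}:=\lambda^{-1/2-1/p}\,T_\kappa(e_{ab}\otimes\Gamma_m).
$$
All sums below run over these $\lambda^2$ pairs. We have $P\xi_N=\sum H_{ab}\xi_{ab}$. The matrix
$Q:=\sum e_{ab}$ has rank one and $\|Q\|_p=\|Q\|_2=\lambda$, so \eqref{F-3.2} gives
\begin{equation}\label{F-4.3}
\Big\|\sum\xi_{ab}\Big\|_{(2)}\le K\bigl(s^{-1}+\lambda^{1/2-1/p}\bigr).
\end{equation}
We show that the signs $H_{ab}$ can be inserted at a small cost.

Note that $\Delta_\eps(e_{ab}\otimes\Gamma_m)\Delta_\eps=\eps_a\eps_b\,e_{ab}\otimes\Gamma_m$.
Lemma \ref{L-4.2}, together with \eqref{F-3.1} and \eqref{F-1.5}, therefore yields
\begin{equation}\label{F-4.4}
\|\eps_a\eps_b\,\xi_{ab}-\xi_{ab}W_\eps\|_{(2)}\le5K/s.
\end{equation}
Form the operator rows $\mathbf W:=2^{-\lambda}(W_\eps)_\eps$ and
$\mathbf C_{ab}:=2^{-\lambda}(\eps_a\eps_bI)_\eps$, each with $4^\lambda$ entries. Then
$\mathbf W\mathbf W^*=\mathbf C_{ab}\mathbf C_{ab}^*=I$. The characters $\eps_a\eps_b$ are
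distinct, so $\mathbf C_{ab}\mathbf C_{cd}^*=0$ for $(a,b)\ne(c,d)$. Hence
$\Lambda:=\sum H_{ab}\mathbf C_{ab}^*\mathbf C_{ab}$ is a contraction with
$\mathbf C_{ab}\Lambda=H_{ab}\mathbf C_{ab}$.

By \eqref{F-4.4} and the triangle inequality, $\eta_{ab}:=\xi_{ab}(\mathbf W-\mathbf C_{ab})$
satisfies $\|\eta_{ab}\|_{(2)}\le5\cdot2^\lambda K/s$ in the Schatten $q$-norm. The contraction
$W:=\mathbf W\Lambda\mathbf W^*$ does not depend on $(a,b)$, and
$$
\xi_{ab}W=H_{ab}\,\xi_{ab}\mathbf C_{ab}\mathbf W^*+\eta_{ab}\Lambda\mathbf W^*
=H_{ab}\,\xi_{ab}+\eta_{ab}(\Lambda-H_{ab}I)\mathbf W^*.
$$
Summing over $(a,b)$ we obtain
$$
\Big\|\sum H_{ab}\xi_{ab}\Big\|_{(2)}\le\Big\|\sum\xi_{ab}\Big\|_{(2)}+10\lambda^22^\lambda K/s.
$$
With \eqref{F-4.3} this proves the bound for $P\xi_N$. The bound for $\xi_NP$ follows by applying
it to the maps $y\mapsto h_N(y)^*$.\qed

\section{Non-embedding theorems}

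The following theorem answers questions (A) and (B) of the Introduction for $1<q<2$.

\begin{thm}\label{T-5.1}
Let $1<q<2$. None of the following spaces embeds coarsely or uniformly into $S_q$:
\begin{itemize}
\item[\rm(i)] $S_p$, where $q<p<2$;
\item[\rm(ii)] $L_p(\cR)$, where $1\le p<2$.
\end{itemize}
\end{thm}

\begin{proof}
Let $E$ be one of these spaces and suppose that it embeds. Take $f$ and $t_0$ from Lemma
\ref{L-1.1}, put $c:=1/t_0$, and fix an integer $J\ge1$.

For $1\le j\le J$ and each power of two $N$ we fix a linear isometry $\iota_{j,N}:S_p^N\to E$. In
case (i), take pairwise orthogonal infinite-dimensional subspaces of $\ell_2$, and let
$\iota_{j,N}$ place a matrix on the first $N$ basis vectors of the $j$th subspace. In case (ii),
let $\iota_{j,N}$ be $N^{1/p}$ times a unital $*$-embedding of the $N\times N$ matrices into
$\cR$.

We first choose the blocks, from the last to the first. Fix a power of two $\lambda$ with
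$K\lambda^{1/2-1/p}\le c/20$. Once the blocks with indices $i>j$ are chosen, take $s_j\ge1$ so
large that
\begin{equation}\label{F-5.1}
\frac{11\lambda^22^\lambda K}{s_j}\le\frac c{20},\qquad
\frac K{s_j}\Bigl(1+\sum_{i>j}\E\bigl(\|X_i\|_p+\|Z_i\|_p\bigr)\Bigr)\le\frac c{10}.
\end{equation}
Then use Lemma \ref{L-3.1} to obtain a $J$-admissible block $(\lambda,s_j,n_j,R_j)$.

For any isometries $\theta_1,\dots,\theta_J$, define $g$ and $T_j$ by \eqref{F-3.3}, and put
$$
g_j(x_1,\dots,x_j):=\E f\Bigl(\sum_{i\le j}\theta_i(x_i+Z_i)\Bigr),\qquad
T_j':=D_jg_j(X_1,\dots,X_j)A_j.
$$
Thus $T_j'$ involves only $\theta_1,\dots,\theta_j$. With the other variables fixed, $g-g_j$ is
of the form $k_{Z_j}(x_j)$, where the map $k$ is bounded in norm by
$1+\sum_{i>j}(\|x_i\|_p+\E\|Z_i\|_p)$. By Lemma \ref{L-1.2}\,(1), \eqref{F-3.1} and
\eqref{F-5.1},
\begin{equation}\label{F-5.2}
\E\|T_j-T_j'\|_q\le c/10.
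\end{equation}

Next we choose the isometries, from the first to the last, together with finite rank orthogonal
projections $0=P_0\le P_1\le\dots\le P_J$. Suppose $\theta_i$ and $P_i$ are chosen for $i<j$. Try
$\theta_j:=\iota_{j,N}\circ\kappa$, with $\kappa$ as in \eqref{F-4.1}. Conditionally on
$X_1,\dots,X_j$, Proposition \ref{P-4.1} applies with $P=P_{j-1}$, $x=X_j$ and
$$
h_N(y):=\E_{\mathbf Z}f\Bigl(\sum_{i<j}\theta_i(X_i+Z_i)+\iota_{j,N}y\Bigr),
$$
and then $\xi_N=T_j'$. The conditional expectations of $\|T_j'\|_q$ are at most $2K$. So Fatou's
lemma and \eqref{F-5.1} show that the mean of $\|P_{j-1}T_j'\|_q+\|T_j'P_{j-1}\|_q$, taken over
$\kappa$ as well, has upper limit at most $c/5$. Hence we can fix $N$ and a value of $\kappa$ for
which
$$
\E\|P_{j-1}T_j'\|_q+\E\|T_j'P_{j-1}\|_q\le3c/10.
$$
Now $T_j'$ is an integrable random element of $S_q$. So there is a finite rank projection
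$P_j\ge P_{j-1}$ with $\E\|T_j'-P_jT_j'P_j\|_q\le c/10$. This completes the construction.

The projections $\Pi_j:=P_j-P_{j-1}$ are pairwise orthogonal. Since
$$
P_jT_j'P_j-\Pi_jT_j'\Pi_j=P_{j-1}T_j'P_j+\Pi_jT_j'P_{j-1},
$$
we have $\E\|T_j'-\Pi_jT_j'\Pi_j\|_q\le2c/5$. Using \eqref{F-5.2} twice and Proposition
\ref{P-3.2}, we get
$$
\E\|\Pi_jT_j\Pi_j\|_q\ge\E\|T_j\|_q-3c/5\ge2c/5.
$$
Put $T:=\sum_jT_j$. Given $\mathbf X$, the $T_j$ are independent and centered, so
$\E\|\Pi_jT\Pi_j\|_q\ge\E\|\Pi_jT_j\Pi_j\|_q$. The pinching inequality
$\|T\|_q^q\ge\sum_j\|\Pi_jT\Pi_j\|_q^q$ and the convexity of the $\ell_q$-norm now give
\begin{equation}\label{F-5.3}
\E\|T\|_q\ge\frac{2c}5\,J^{1/q}.
\end{equation}

For an upper bound, note that $T=Dg(\mathbf X)(A_1,\dots,A_J)$. Given $\mathbf X$, the vector
$(A_j)_j$ is Gaussian, and $(A_j)_j\prec\mathbf Z$ by \eqref{F-3.1}. Apply Lemma
\ref{L-1.2}\,(2) to $F$, with the seminorm $\|\sum_j\theta_jx_j\|_E$ on its domain. This gives
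\begin{equation}\label{F-5.4}
\E\|T\|_q\le K\Bigl(1+\Big\|\sum_j\theta_jA_j\Big\|_{(2)}\Bigr).
\end{equation}
In case (i) we have $\|\sum_j\theta_jA_j\|_p^p=\sum_j\|A_j\|_p^p$ and $\|A_j\|_{(2)}\le1$.
Minkowski's inequality in $L_{2/p}$ shows that $\|\sum_j\theta_jA_j\|_{(2)}\le J^{1/p}$.

In case (ii) we have $\|\theta_jy\|_{L_2(\cR)}=n_j^{1/p-1/2}\|y\|_2$ and
$\E\|A_j\|_2^2=(n_j/2)^{1-2/p}$, so $\E\|\theta_jA_j\|_{L_2(\cR)}^2\le2$. The $A_j$ are independent
and centered, and the norm of $L_p(\cR)$ is at most that of $L_2(\cR)$. Hence
$\|\sum_j\theta_jA_j\|_{(2)}\le\sqrt{2J}$.

The constants $c$ and $K$ do not depend on $J$. In both cases \eqref{F-5.3} and \eqref{F-5.4}
contradict each other for large $J$.
\end{proof}

If a von Neumann algebra $\cM$ is not of type I, then $L_p(\cM)$ contains an isometric copy of
$L_p(\cR)$ (see \cite{Ma} and \cite[Section 3]{PX}). So part (ii) has the following consequence.

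\begin{cor}\label{C-5.2}
Let $1\le p<2$ and $1<q<2$. If $L_p(\cM)$ embeds coarsely or uniformly into $S_q$, then $\cM$ is
of type I.
\end{cor}

For Schatten classes, the exponents outside $(q,2)$ can be handled by type and cotype.

\begin{thm}\label{T-5.3}
Let $1<q<2$ and $1\le p\le\infty$. Then the following conditions are equivalent:
\begin{itemize}
\item[\rm(i)] $S_p$ embeds coarsely into $S_q$;
\item[\rm(ii)] $S_p$ embeds uniformly into $S_q$;
\item[\rm(iii)] $S_p$ is linearly isometric to a subspace of $S_q$;
\item[\rm(iv)] $p=q$ or $p=2$.
\end{itemize}
\end{thm}

\begin{proof}
A row of $S_q$ is isometric to the Hilbert space $S_2$, so (iv) implies (iii). Clearly (iii)
implies (i) and (ii). Assume (i) or (ii). The range $q<p<2$ is excluded by Theorem \ref{T-5.1}.
The space $S_q$ has nontrivial type and cotype $2$ \cite{TJ}, and $S_p$ contains $\ell_p$ (or
$c_0$ if $p=\infty$). So $p>2$ is excluded by the theorem of Mendel and Naor quoted in the
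Introduction.

Finally suppose $p<q$. Take $f$ and $t_0$ from Lemma \ref{L-1.1}, a single $1$-admissible block
with $s=\lambda$, and any isometry $\theta_1$. For $1\le a\le\lambda$ let $Q_a$ be obtained from
$H$ by keeping only the $a$th row, so that $\|Q_a\|_p=\|Q_a\|_2=\lambda^{1/2}$. Changing the signs
of rows of $H_0$ gives another Hadamard matrix. Hence Proposition \ref{P-3.2}, \eqref{F-1.2} and
\eqref{F-3.2} give, for independent random signs $\eps_a$,
$$
\frac1{t_0}\le\E\Big\|\sum_{a=1}^\lambda\eps_a\,Dg(X)Q_a^X\Big\|_q
\le\lambda^{1/q}K\bigl(\lambda^{-1}+\lambda^{-1/p}\bigr).
$$
This is false for large $\lambda$.
\end{proof}

We have not settled (A) and (B) at the endpoint $q=1$. There \eqref{F-1.3} gives no decay and
\eqref{F-1.4} fails. We also do not know the converse of Corollary \ref{C-5.2} for $p=q$ and
separable $L_q(\cM)$. The basic case is whether $L_q([0,1];S_q)$ embeds coarsely or uniformly
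into $S_q$.

\end{document}
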